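\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\tg}{\mathfrak{t}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Quantization and the $K$-multiplicities of irreducible representations]{Quantization, reduction and the $K$-multiplicities of all irreducible representations}
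\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $K$-multiplicities of any irreducible admissible representation of a real semisimple group are computed on the symplectic reductions of its characteristic variety, both as Riemann--Roch numbers and as dimensions of spaces of sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

Paradan \cite{P1} proved that the $K$-multiplicities of the discrete series obey the `quantization commutes with reduction' principle of Guillemin and Sternberg \cite{GS}. We extend this principle to the whole admissible dual, with no assumption of temperedness, unitarity or regularity.

\subsection{Admissible representations and $K$-multiplicities}

Throughout, $G$ is a connected real semisimple Lie group with finite center, $\theta$ is a Cartan involution, $\g=\kk\oplus\p$ is the Cartan decomposition, and $T$ is a maximal torus of the maximal compact subgroup $K$. The group $G$ need not be linear, and its rank may exceed that of $K$. We write $\Lambda^*\subset\tg^*$ for the weight lattice, $W$ for the Weyl group of $K$, $\tg^*_+$ for a Weyl chamber, and $\rho_c$ for the half sum of the positive roots of $K$. The irreducible $K$-module of highest weight $\mu\in\Lambda^*_+=\Lambda^*\cap\tg^*_+$ is $V_\mu$.

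Let $\pi$ be an irreducible $(\g,K)$-module. We want to compute
$$
m_\mu(\pi)=\dim\operatorname{Hom}_K(V_\mu,\pi).
$$

\subsection{Quantization commutes with reduction}

If $\pi$ is the discrete series attached to a coadjoint orbit $G\cdot\lambda$, then $m_\mu(\pi)$ is the index of a $\mathrm{Spin}^c$ Dirac operator on the reduction of $G\cdot\lambda$ at a regular value close enough to $\mu+\rho_c$ \cite{P1}. Duflo and Vergne \cite{DuV} extended this to tempered representations with regular parameter. Hochs, Song and Yu \cite{HSY} extended it to all tempered representations, and all standard representations, of linear groups. Paradan \cite{P2} treated admissible restrictions of discrete series to non-compact subgroups.

A general $\pi$ is only an integral combination of standard representations. For such a $\pi$ these results give an alternating sum of indices on different spaces. We obtain a formula on a single reduced space, with no cancellation. Since $\pi$ has in general no real coadjoint orbit, we first say what is to be reduced.

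\subsection{Realisation of the irreducible representations}\label{s.real}

Let $B$ be the flag variety of $\g_\C$. Its line bundles $\OO(\nu)$ and its sheaves $\D_\lambda$ of twisted differential operators are normalized so that $\OO(\nu)$ is a $\D_{\nu+\rho}$-module, and is ample when $\nu$ is regular dominant. Fix a representative $\lambda$ of the infinitesimal character of $\pi$ with $\re\lambda$ dominant. Then $\pi=\Gamma(B,\M)$ for a unique irreducible $K_\C$-equivariant $\D_\lambda$-module $\M$ \cite{BB1}. Let $\CC(\pi)$ be the characteristic cycle of $\M$, and let
$$
M_\pi\subset T^*B
$$
be its support. This Lagrangian variety replaces the coadjoint orbit.

If $\lambda$ is real, $\M$ has a canonical Hodge filtration \cite{DaV}, and we put $\F_\pi=\gr\M$. In general, Lemma \ref{l.def} deforms $\M$ to a $\D_{\re\lambda}$-module with the same characteristic cycle and the same $K$-multiplicities, and we define $\F_\pi$ from the semisimplification of that module. The coherent sheaf $\F_\pi$ has support $M_\pi$. It replaces the prequantum line bundle twisted by half-forms.

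A real regular dominant $\lambda'$ identifies $B$ with a coadjoint orbit of the compact form $\kk\oplus i\p$. The embedding $T^*B\subset B\times\g_\C^*$ then gives a K\"ahler form on $T^*B$, and a moment map
$$
\Phi=\Phi_{\lambda'}:T^*B\longrightarrow\kk^*
$$
which is proper on $M_\pi$. Suppose that $\lambda'$ is rational, and that $\xi$ is a rational point of the interior of $\tg^*_+$. Then the reduced space
$$
(M_\pi)_\xi=\big(M_\pi\cap\Phi^{-1}(\xi)\big)/T
$$
is a projective variety. The sheaf $\F_\pi\otimes\C_{-\mu}$ induces a coherent sheaf $\F_{\pi,\mu}$ on $\Phi^{-1}(\xi)/T$, supported on $(M_\pi)_\xi$. See Section \ref{s.K} for these facts.

\subsection{The results}

Let $R_n$ be a list containing one element of each pair $\pm\alpha$ of non-zero weights of $T$ on $\p_\C$, counted with multiplicity. Consider the $W$-invariant zonotope
$$
Z=\sum_{\alpha\in R_n}\big[-\tfrac12,\tfrac12\big]\,\alpha\ \subset\tg^*.
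$$
For $x$ in the finite set $B^T$, let $\nu_x\in\tg^*$ be the weight of $\OO(\nu)$ at $x$, extended linearly in $\nu$.

\begin{defi}
A pair $(\lambda',\xi)$ of rational regular dominant elements is {\em adapted} to $\mu\in\Lambda^*$ if
\begin{equation}\label{adapted}
\mu+\rho_c-\xi+(\lambda'-\re\lambda)_x\in Z\qquad\text{for all }x\in B^T.
\end{equation}
\end{defi}

If $\re\lambda$ is regular and rational, one can take $\lambda'=\re\lambda$, and the condition is just $\xi\in\mu+\rho_c+Z$. In all cases, $(\lambda',\mu+\rho_c)$ is adapted to $\mu\in\Lambda_+^*$ when $\lambda'$ is close to $\re\lambda$ and agrees with it on the compact factors of $\g$.

\begin{theo}\label{main}
Let $\pi$ be any irreducible $(\g,K)$-module, let $\mu\in\Lambda^*_+$, and let $(\lambda',\xi)$ be adapted to $\mu$.

(i) We have $H^j((M_\pi)_\xi,\F_{\pi,\mu})=0$ for $j>0$, and
$$
m_\mu(\pi)=\dim H^0\big((M_\pi)_\xi,\F_{\pi,\mu}\big).
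$$
If $\lambda$ is real, this $H^0$ is canonically the graded space of $\operatorname{Hom}_K(V_\mu,\pi)$ for the Hodge filtration.

(ii) If $\xi$ is a regular value of $\Phi$, then
$$
m_\mu(\pi)=\int_{\CC(\pi)_\xi}e^{[\lambda]-[\mu+\rho_c]}\,\widehat A(\p)\ +\ \sum_{t\neq1}I_t.
$$
Here $\CC(\pi)_\xi$ is the reduced cycle and brackets denote first Chern classes. The finite sum runs over the $t\in T$ having a fixed point in $M_\pi\cap\Phi^{-1}(\xi)$, and the orbifold term $I_t$ is the integral given in (\ref{RR}).
\end{theo}

For a discrete series, $M_\pi$ is a K\"ahler model of $G\cdot\lambda$, and (ii) is the $\mathrm{Spin}^c$ index formula of \cite{P1} for this model. Part (i) holds at singular values without any shift. The small shift of \cite{P1,HSY} is replaced by the explicit range $Z$, and no larger $W$-invariant range is valid for all $\pi$. These points are explained in Subsection \ref{s.rem}.

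It follows from \cite{P1,HSY} that the shifted $K$-types of a tempered representation lie inside its moment set. For a regular parameter we determine the moment set exactly from the $K$-types.

\begin{theo}\label{moment}
Suppose that $G$ has no compact factor and that $\re\lambda$ is regular. Then
$$
\Phi_{\re\lambda}(M_\pi)\cap\tg^*_+\ =\ \tg^*_+\cap\bigcup_{m_\mu(\pi)\neq0}\big(\mu+\rho_c+Z\big).
$$
\end{theo}

Finally, Theorem \ref{sub} replaces $K$ by a non-compact reductive subgroup $H$, and $V_\mu$ by an irreducible Harish-Chandra module of $H$. It needs no admissibility or properness assumption, and it covers all the Ext groups. Unlike Theorem \ref{main}, it is proved only for real infinitesimal characters.

\subsection{Outline of the proof}

The vanishing theorem of Davis and Vilonen \cite{DaV} identifies $\pi|_K$ with the cohomology of $\F_\pi$ on $T^*B$. We must show that the unstable strata contribute nothing to the multiplicities. We use the method of weights of Teleman \cite{Te}, in the form given by Halpern-Leistner \cite{HL}. McGerty and Nevins \cite{MN} adapted that method to $\D$-modules with unstable singular support, and our numerical shift is the one that appears in their work.

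The difficulty is that $\F_\pi$ is singular and is not known explicitly. The key step is Lemma \ref{window}, which bounds the weights of the graded sheaf of any equivariant mixed Hodge module along a fixed locus in the cotangent bundle. The bound has the shape of the windows of \cite{HLS}. Related Koszul complexes of Hodge modules are studied in \cite{CD}.

Section \ref{s.K} deduces Theorem \ref{main}(i). Part (ii) is proved in Section \ref{s.RR}, using Ginzburg's limit formula \cite{Gi}. It is a counterpart for multiplicities of the character formulas of Rossmann and of Schmid and Vilonen, which are integrals over characteristic cycles (see \cite{SV}). Theorem \ref{moment} is proved in Section \ref{s.mom} by Dahmen--Micchelli theory, which was applied to $K$-multiplicities in \cite{DuV}.

\bigskip
\begin{center}{\bf Notation}\end{center}

\begin{itemize}
\item[] $\tr^+_\beta(E)$ : sum of the positive weights of a one-parameter subgroup $\beta$ on $E$, or on $E_\C$ if $E$ is real. Thus $\max_Z\langle\,\cdot\,,\beta\rangle=\frac12\tr^+_\beta(\p)$.
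\item[] $X^\beta$, $X^t$ : fixed point sets.
\item[] $X^{ss}$ : semistable locus.
\item[] $T^*_KB$ : union of the conormal bundles of the $K_\C$-orbits in $B$.
\item[] $\mathfrak n_c$ : sum of the positive root spaces of $\kk_\C$.
\end{itemize}

Hodge modules are left algebraic complex mixed Hodge modules, as in \cite{DaV,SS}. Equivariant $\D$-modules are strongly equivariant, and their filtrations are taken invariant. The weights of a vector bundle are those of its fibers.

\section{Reduction of Hodge modules}

\subsection{Weights along a fixed locus}

Let $a_1,\dots,a_n$ be integers. Grade the Weyl algebra of $\C^n$ by $\deg\partial_i=a_i=-\deg z_i$, and let $\zeta_i$ be the symbol of $\partial_i$. Let $(M,F)$ underlie a mixed Hodge module on $\C^n$. Suppose that $M=\bigoplus_wM_w$ is a graded module and that each $F_pM$ is graded. We say that $M$ has {\em exponent} $c\in\R$ if
$$
w-c+\sum_ia_iz_i\partial_i
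$$
is locally nilpotent on $M_w$ for every $w$.

\begin{lem}\label{window}
Let $M$ have exponent $c$. Form the Koszul complex of $\gr^FM$ with respect to all the $z_i,\zeta_i$ with $a_i\neq0$, graded so that its differential has degree $0$. Its homology lies in the degrees $w$ such that
$$
\Big|\,w-c-\frac12\sum_ia_i\,\Big|\le\frac12\sum_i|a_i|.
$$
\end{lem}

{\em Proof.} We use induction on the number of non-zero $a_i$. If there are none, then $M_w=0$ for $w\neq c$.

Suppose that $a_1\neq0$, and write $z,\partial,\zeta$ for $z_1,\partial_1,\zeta_1$. Let $V^\alpha M$, $\alpha\in\R$, be the decreasing $V$-filtration along $z=0$, so that $z\partial-\alpha$ is nilpotent on $\gr_V^\alpha M$. It is exhaustive and discretely indexed, and it is graded because it is unique. We use the following basic properties of Hodge modules \cite{Sa1,Sa2,SS}:
\begin{itemize}
\item[(a)] $z:F_pV^\alpha M\to F_pV^{\alpha+1}M$ is bijective for $\alpha>-1$;
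\item[(b)] $\partial:F_p\gr_V^\alpha M\to F_{p+1}\gr_V^{\alpha-1}M$ is bijective for $\alpha<0$;
\item[(c)] for $\alpha\in[-1,0]$, the filtered module $\gr_V^\alpha M$ underlies a mixed Hodge module on $z=0$, up to a shift of $F$.
\end{itemize}
By (a) and (b), property (c) holds for all $\alpha$. The module $\gr_V^\alpha M$ has exponent $c-a_1\alpha$.

Give $E=\gr^FM$ the induced filtration, so that $\gr_V^\alpha E=\gr^F\gr_V^\alpha M$. Let $C$ be the Koszul complex of $E$ for the pair $z,\zeta$. It has generators $e_z,e_\zeta$ of degrees $-a_1,a_1$. Filter it by the subcomplexes
$$
V^\alpha C=\big[\,V^\alpha E\,e_ze_\zeta\longrightarrow V^{\alpha-1}E\,e_z\oplus V^{\alpha+1}E\,e_\zeta\longrightarrow V^\alpha E\,\big].
$$
By (a), $V^\alpha C$ is acyclic for $\alpha>0$. By (b), $\gr_V^\alpha C$ is acyclic for $\alpha<-1$. Hence, as a complex of modules over the remaining variables, $C$ is quasi-isomorphic to $V^{-1}C/V^{>0}C$. This is a finite extension of the complexes $\gr_V^\alpha C$ with $\alpha\in[-1,0]$.

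When the degrees of $e_z$ and $e_\zeta$ are included, each of the four summands of $\gr_V^\alpha C$ is the graded module of a mixed Hodge module on $\C^{n-1}$ of the same exponent $c-a_1\alpha$. Apply the induction hypothesis to these summands. Since $|a_1\alpha+\frac12a_1|\le\frac12|a_1|$, the lemma follows. $\Box$

\subsection{Removing the unstable strata}

Let $S\to R$ be a homomorphism with finite kernel between connected complex reductive groups, with Lie algebras $\mathfrak s,\mathfrak r$. Let $X$ be the flag variety of $R$, let $\chi$ be a real parameter, and let $\N$ be a mixed Hodge $\D_\chi$-module on $X$.

\begin{theo}[Davis--Vilonen {\cite[Theorem 1.3]{DaV}}]\label{DV}
If $\chi$ is dominant, then $H^j(X,F_p\N)=0$ for all $j>0$ and all $p$.
\end{theo}

Suppose now that $\N$ is $S$-equivariant. Let $E$ be a finite-dimensional $S$-module. Let $\chi'$ be rational regular dominant, and define $(T^*X)^{ss}$ by a multiple of $\OO(\chi')$.

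\begin{prop}\label{QR}
Suppose that, for every one-parameter subgroup $\beta$ of $S$, every $x\in X^\beta$ and every weight $e$ of $\beta$ on $E$,
\begin{equation}\label{ineq}
\langle(\chi-\chi')_x,\beta\rangle+e\ \le\ \tfrac12\tr^+_\beta(\mathfrak r)-\tr^+_\beta(\mathfrak s).
\end{equation}
Then restriction gives isomorphisms
$$
H^j(T^*X,\gr\N\otimes E)^S\simeq H^j((T^*X)^{ss},\gr\N\otimes E)^S.
$$
If $\chi$ is dominant, these spaces vanish for $j>0$, and equal $\gr(\Gamma(X,\N)\otimes E)^S$ for $j=0$.
\end{prop}

{\em Proof.} The last assertion follows from Theorem \ref{DV}. Put $\mathcal G=\gr\N\otimes E$.

The smooth variety $T^*X$ is projective over an affine variety. So its unstable locus has a finite Kempf--Ness stratification \cite[\S2]{HL}. Each stratum has the form $\Sigma=S\times_PY$. Here $P$ is the parabolic subgroup attached to a one-parameter subgroup $\beta$, and $Y$ is the set attracted by $\beta$ to an open subset $Y_0$ of a component of $(T^*X)^\beta$. Moreover
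\begin{equation}\label{neg}
\langle\chi'_x,\beta\rangle<0
\end{equation}
for $x$ in the projection of $Y_0$. We remove the strata one at a time. It suffices to show that the local cohomology of $\mathcal G$ along $\Sigma$ has no $S$-invariants.

Let $a_i$ be the weights of $\beta$ on $T_xX$. Then $\sum|a_i|=\tr^+_\beta(\mathfrak r)$ and $\frac12\sum a_i=\langle\rho_x,\beta\rangle$. Take a $\beta$-stable big cell $\C^n$ centered at $x$, with linear coordinates. The opposite unipotent group trivializes the twist on this cell. Equivariance says that $\N$ becomes there a graded Hodge module of exponent $\langle(\chi-\rho)_x,\beta\rangle$. The fixed locus in $T^*\C^n$ is defined by the $z_i,\zeta_i$ with $a_i\neq0$. By Lemma \ref{window}, the weights on the cohomology of the derived restriction of $\gr\N$ to $Y_0$ are at most
$$
\langle\chi_x,\beta\rangle+\tfrac12\tr^+_\beta(\mathfrak r).
$$

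Along $Y_0$, the tangent weights of $T^*X$ are the $\pm a_i$. The normal bundle $N$ of $\Sigma$ is the quotient of the negative part of the tangent bundle by the negative part of $\mathfrak s$. So its weights are negative, and $\det N$ has weight $\tr^+_\beta(\mathfrak s)-\tr^+_\beta(\mathfrak r)$. By (\ref{ineq}) and (\ref{neg}), each of the complexes
$$
\mathcal G_k=(\mathcal G\otimes^L\OO_\Sigma)\otimes\det N\otimes\operatorname{Sym}^kN,\qquad k\ge0,
$$
has only negative weights after derived restriction to $Y_0$.

Up to a shift, the $\mathcal G_k$ are the quotients of the filtration of $R\Gamma_\Sigma\mathcal G$ by order of pole. The invariant cohomology of $\mathcal G_k$ on $\Sigma$ is the cohomology of $P$ with coefficients in $R\Gamma(Y,\mathcal G_k|_Y)$. It is computed by the Levi invariants of
$$
\wedge^\bullet\mathfrak u_P^*\otimes R\Gamma(Y,\mathcal G_k|_Y),
$$
where $\mathfrak u_P$ is the nilradical. The weights on $\mathfrak u_P^*$, and on the conormal bundle of $Y_0$ in $Y$, are negative. Filter by the powers of the ideal of $Y_0$; this filtration is finite in each weight. We see that $\beta$ has only negative weights on the cohomology of the last complex, so there are no invariants. $\Box$

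\section{Quantization commutes with reduction}\label{s.K}

The projection to $\g_\C^*$ maps $T_K^*B$ properly to the nilpotent cone of $\p_\C^*$. Every $K_\C$-orbit in this cone has $0$ in its closure \cite{KR}. This has two consequences.

First, the cohomology of an equivariant coherent sheaf supported on $T_K^*B$ has finite $K$-multiplicities. Second, the quadratic moment map of $\g_\C^*$ vanishes on the cone only at $0$. Hence $\Phi_{\lambda'}$ is proper on $T_K^*B$, uniformly for bounded $\lambda'$.

\subsection{Passing to a real parameter}

The next lemma is a geometric form of the classical reduction to real infinitesimal character; compare \cite{SpV}. Put $\lambda_s=\re\lambda+s\im\lambda$, and let $\D$ be the sheaf of $\C[s]$-algebras with fibers $\D_{\lambda_s}$. By a {\em family} we mean a coherent equivariant $\D$-module $\LL$ without $\C[s]$-torsion.

Take a good filtration of a family, with $s$ of degree $0$. Then $\gr\LL$ is coherent and supported on $T_K^*B\times\C$. So the $K$-isotypic parts of $H^j(B,\LL)$ are finitely generated over $\C[s]$. By homotopy invariance, the class of $\gr\LL_s$ in the Grothendieck group of equivariant coherent sheaves on $T_K^*B$ does not depend on $s$.

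\begin{lem}\label{l.def}
Every irreducible equivariant $\D_\lambda$-module $\M$ is the fiber of a family at $s=i$.
\end{lem}

{\em Proof.} In this proof $\lambda$ is arbitrary.

{\em First case: $\im\lambda$ is dominant.} Suppose that the orbit of $x\in B$ carries a non-zero equivariant connection for the twist $\lambda$. Then $\lambda-\rho$ integrates to a character of the identity component of the stabilizer. Therefore $\theta\im\lambda=-\im\lambda$ on a $\theta$-stable Cartan subalgebra of the Borel subalgebra $\mathfrak b_x$.

Let $\mathfrak q\supset\mathfrak b_x$ be the parabolic subalgebra defined by $\im\lambda$. It is opposite to $\theta\mathfrak q$, so it lies in the open $K_\C$-orbit $O$ of its partial flag variety. The character $\im\lambda$ vanishes on $\kk_\C\cap\mathfrak q$, so the twist by $\im\lambda$ is equivariantly trivial on $O$. Thus $\D$ is a constant family over the inverse image $U\subset B$ of $O$.

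Let $\LL$ be a coherent equivariant extension of $\M|_U[s]$ inside its direct image to $B$. It is a family, and its fiber at $i$ agrees with $\M$ on $U$. We have just seen that no non-zero equivariant $\D_\lambda$-module is supported outside $U$. So this fiber is $\M$.

{\em General case.} After tensoring with a line bundle, we may assume that $\re\lambda$ is regular dominant. Let $\lambda^\circ$ be the conjugate of $\lambda$ for which $\im\lambda^\circ$ is dominant and $\re\lambda^\circ$ is dominant on the roots orthogonal to $\im\lambda^\circ$. Localization is an equivalence at both $\lambda$ and $\lambda^\circ$ \cite{BB1}. So $\Gamma(\M)=\Gamma(\M^\circ)$ for an irreducible $\D_{\lambda^\circ}$-module $\M^\circ$. By the first case, $\M^\circ$ is the fiber at $i$ of a family $\LL^\circ$.

Apply Nakayama's lemma to each $K$-isotypic part. Since $\M^\circ$ has no higher cohomology, $\Gamma(\LL^\circ)$ has fiber $\Gamma(\M)$ at $i$. The same is then true of any finitely generated submodule $\Pi\subset\Gamma(\LL^\circ)$ which maps onto this fiber.

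The coherent module $\D\otimes_{U(\g_\C)[s]}\Pi$ has fiber $\M$ at $i$. Its generic fiber is non-zero, by the localization theorem over $\overline{\C(s)}$. Its quotient by torsion is therefore a family with non-zero fibers. The fiber at $i$ is a quotient of $\M$, so it equals $\M$. $\Box$

\medskip

We return to $\pi=\Gamma(B,\M)$ with $\re\lambda$ dominant. Let $\M_\R$ be the semisimplification of the fiber at $0$ of such a family; if $\lambda$ is real, take $\M_\R=\M$. This module underlies an equivariant Hodge module \cite{DaV}, and by definition $\F_\pi=\gr\M_\R$.

The sheaves $\F_\pi$ and $\gr\M$ have the same class on $T_K^*B$. Hence $\M_\R$ and $\M$ have the same characteristic cycle and the same equivariant Euler characteristic. Neither has higher cohomology, so $\Gamma(B,\M_\R)\simeq\pi$ as $K$-modules.

\subsection{Proof of Theorem \ref{main}(i)}

Let $B_K=K/T$, with the complex structure whose tangent weights at the base point are the negative roots. The line bundle $L_{-\mu}=K\times_T\C_{-\mu}$ has space of sections $V_\mu^*$. Put
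$$
A=T^*B\times B_K,
$$
and polarize $A$ by $\OO(\lambda')\boxtimes L_{-\xi}$. The Kempf--Ness theorem identifies $A^{ss}\git K_\C$ with $\Phi^{-1}(\xi)/T$. It identifies the quotient of $M_\pi\times B_K$ with $(M_\pi)_\xi$. The latter is projective, because the invariant regular functions on $M_\pi\times B_K$ are locally constant. We define $\F_{\pi,\mu}$ as the invariant direct image of $\F_\pi\boxtimes L_{-\mu}$ under the quotient map. Thus
$$
H^j((M_\pi)_\xi,\F_{\pi,\mu})=H^j(A^{ss},\F_\pi\boxtimes L_{-\mu})^K.
$$

We apply Proposition \ref{QR} to
$$
X=B\times B_K,\quad \mathfrak r=\g_\C\oplus\kk_\C,\quad S=K_\C,\quad \N=\M_\R\boxtimes L_{-\mu},\quad E=\C.
$$
The sheaf $\gr\N$ is $\F_\pi\boxtimes L_{-\mu}$, carried by the closed subvariety $A\subset T^*X$. The right side of (\ref{ineq}) is $\frac12\tr_\beta^+(\p)$.

The weights of $\chi-\chi'$ at the points of $X^T$ are the $W$-translates of the vectors
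$$
(\re\lambda-\lambda')_x-(\mu+\rho_c-\xi),\qquad x\in B^T.
$$
They lie in $Z$ by (\ref{adapted}). Every $\beta$ is conjugate into $T_\C$, and then every component of $X^\beta$ meets $X^T$. So (\ref{ineq}) holds, and
\begin{equation}\label{restr}
H^j((M_\pi)_\xi,\F_{\pi,\mu})=H^j(A,\F_\pi\boxtimes L_{-\mu})^K.
\end{equation}
So far $\mu$ could be any weight to which $(\lambda',\xi)$ is adapted. If $\mu$ is dominant, so is $\chi$. Then (\ref{restr}) vanishes for $j>0$, and equals $\gr(\Gamma(B,\M_\R)\otimes V_\mu^*)^K$ for $j=0$. $\Box$

\subsection{The discrete series, and the size of the shift}\label{s.rem}

Let $\pi$ be the discrete series with parameter $\lambda$. Choose $R_n$ positive for $\lambda$, with half sum $\rho_n$. Then $M_\pi\simeq K\times_T\p$ is the conormal bundle of a closed orbit, and $\F_\pi$ is the line bundle of weight $\lambda-\rho_c+\rho_n$. The canonical bundle $\kappa$ of $M_\pi$ has weight $2\rho_n-2\rho_c$, so
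$$
\F_\pi^2\otimes\kappa^{-1}=\OO(2\lambda).
$$
Thus $\F_\pi$ is a $\kappa$-prequantum line bundle in the sense of \cite{P1}. At a regular value, the Euler characteristic of $\F_{\pi,\mu}$ is the $\mathrm{Spin}^c$ index with determinant line bundle induced by $\OO(2\lambda)\otimes\C_{-2(\mu+\rho_c)}$, as in \cite{P1}.

The map $[k,v]\mapsto ke^v\lambda$ identifies $K\times_T\p$ with $G\cdot\lambda$. Both moment maps satisfy $(\Phi[1,v],\lambda)\ge\|\lambda\|^2+c\|v\|^2$ for some $c>0$, so they are properly homotopic. This is the sense in which $M_\pi$ is a model of the orbit.

Next we show that $Z$ cannot be enlarged. A $W$-invariant set not contained in $Z$ contains a vector $\delta$ with $\langle\delta,\beta\rangle>\frac12\tr^+_\beta(\p)$, for some $\beta$ which is dominant for $K$ and regular for $\g$. Use the positive roots of $\g$ defined by $\beta$. Let $\pi$ be finite-dimensional with highest weight $2k\rho$, $k\gg0$, and take $\lambda'=\lambda$. Then $\mu=2k\rho|_\tg$ occurs in $\pi$, and $\xi=\mu+\rho_c+\delta$ is regular dominant. But $\langle\xi,\beta\rangle$ exceeds $\langle(2k+1)\rho,\beta\rangle$, which is the maximum of $\langle\Phi,\beta\rangle$ on $M_\pi=B$. So $(M_\pi)_\xi$ is empty.

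\section{The Riemann--Roch formula on the reduced cycle}\label{s.RR}

\subsection{The Chern character of a graded module}

Let $t\in T$, and let $E$ be an equivariant bundle over a space fixed by $t$. Let $y_j$ be its equivariant Chern roots, and $u_j$ the corresponding eigenvalues of $t$. Put
$$
\ch_t(E)=\sum_ju_je^{y_j},\qquad
\Td_t(E)=\prod_{u_j=1}\frac{y_j}{1-e^{-y_j}}\prod_{u_j\neq1}\frac1{1-u_j^{-1}e^{-y_j}}.
$$
If $r(E)$ is the number of $u_j\neq1$, then
\begin{equation}\label{dual}
\Td_t(E^*)\,\Td_t(E)^{-1}\,\ch_t(\det E)=(-1)^{r(E)}.
\end{equation}
Locally free resolutions define $\ch_t$ for coherent sheaves on a smooth variety. It takes values in the completed $T$-equivariant cohomology of the fixed locus, with supports.

For a coherent equivariant $\D_\lambda$-module $\M$, consider the function
$$
\varphi_t(x)=\sum_k(-1)^k\tr\big(t\mid\operatorname{Tor}_k^{\OO_B}(\M,\C_x)\big),\qquad x\in B^t.
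$$
It is constructible. Let $C^t$ be its characteristic cycle in $T^*(B^t)=(T^*B)^t$. The sign convention is that the Euler characteristic of the derived fibers of a regular holonomic module corresponds to the characteristic cycle of that module. In particular $C^1=\CC(\M)$. Write $\Omega$ for the cotangent bundle of $B$, viewed as a vector bundle.

\begin{prop}\label{chern}
In cohomology with supports in $(T_K^*B)^t$, we have
$$
e^{[\rho-\lambda]}\,\Td_t(\Omega)\,\ch_t(\gr\M)=[C^t].
$$
\end{prop}

{\em Proof.} Both sides are additive in $\M$. So we may assume that $\M=j_*\tau$, the direct image of an equivariant twisted connection on an orbit $j:Q\to B$. By \cite[\S3.5]{BB2}, some $\OO(\phi)|_{\overline Q}$ has an invariant section $f$ whose zero set is exactly $\overline Q\setminus Q$.

Filter the family of algebras $\D_{\lambda+s\phi}$, now giving $s$ degree $1$. The graded algebra defines the total space $\mathcal T\to\C$ of a family of twisted cotangent bundles, with $\mathcal T_0=T^*B$. Consider
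$$
\Gamma=\bigcup_{s\neq0}\big(T_Q^*B+s\,d\log f\big)\subset\mathcal T.
$$
It is closed in $\mathcal T\setminus\mathcal T_0$, because $d\log f$ has a pole along every curve tending to the boundary of $Q$.

Choose a coherent equivariant submodule $\LL\subset j_*(\tau[s]f^s)$, generated by an $\OO$-coherent subsheaf of $f^sj_*\tau$, with poles of such high order that $\LL/s\LL=\M$. We use two theorems of Ginzburg \cite[\S\S2, 3]{Gi}. First, $\gr\LL$ is supported on $\overline\Gamma$. Second, the direct image of a regular holonomic module across $f=0$ has as characteristic cycle the limit, for $s\to0$, of the translates of its characteristic cycle by $s\,d\log f$.

Consider on $\mathcal T^t$ the class
$$
\gamma=e^{[\rho-\lambda]}\,\Td_t(\Omega)\,\ch_t(\gr\LL).
$$
Its restriction to $s=0$ is the left side of the proposition.

Over $s\neq0$, the sheaf $\gr\LL$ has the class of the bundle $\tau\otimes\det N_Q$ on $\Gamma$, where $N_Q$ is the normal bundle of $Q$. The normal bundle of $\Gamma$ has the class of $T^*Q+N_Q$, while $\Omega|_Q=T^*Q+N_Q^*$.

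Let $Q_l$ be a component of $Q^t$, and $\Gamma_l$ the part of $\Gamma^t$ above it. The variety $Q_l$ is homogeneous under the identity component of the centralizer of $t$ in $K_\C$. The isotropy algebra acts on $\tau$ by the scalar $\lambda-\rho$. Hence $\ch_t(\tau)=\tr(t|\tau)\,e^{[\lambda-\rho]}$ on $Q_l$. The Koszul resolution and (\ref{dual}) now give, over $s\neq0$,
$$
\gamma=\sum_lc_l\,[\Gamma_l],\qquad c_l=(-1)^{r(N_Q)}\tr(t|\tau)\big|_{Q_l}.
$$

So $\gamma-\sum c_l[\overline{\Gamma_l}]$ is the direct image of a class on the fiber $s=0$. That fiber has trivial normal bundle, so this difference restricts to zero on it. By Ginzburg's second theorem, applied in $B^t$, the restriction of $[\overline{\Gamma_l}]$ is the characteristic cycle of the direct image of $\OO_{Q_l}$. This is the cycle of the function $(-1)^{\operatorname{codim}_{B^t}Q_l}\,1_{Q_l}$.

Finally, $\varphi_t$ vanishes off $Q$ and equals $(-1)^{\operatorname{codim}_BQ}\tr(t|\tau)$ on $Q^t$. The two codimensions differ by $r(N_Q)$, which proves the formula. $\Box$

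\medskip

In particular, $C^t$ is supported in the characteristic variety of $\M$.

\subsection{Proof of Theorem \ref{main}(ii)}

Since $\xi$ is a regular value, $A^{ss}/K_\C$ is the orbifold $\Phi^{-1}(\xi)/T$. Its tangent bundle is induced by the virtual $T$-bundle
$$
TB+\Omega+TB_K-\kk_\C=TB+\Omega-\mathfrak n_c-\tg_\C.
$$
Restricting $[C^t]$ to $\Phi^{-1}(\xi)^t$ and dividing by $T$ gives a compact cycle $C^t_\xi$. For $t=1$ it is the effective algebraic cycle $\CC(\pi)_\xi=(\CC(\pi)\times B_K)^{ss}/K_\C$.

Apply the orbifold Riemann--Roch theorem \cite{Ka,To} to the compactly supported sheaf induced by $\F_\pi\boxtimes L_{-\mu}$. As $\F_\pi$ and $\gr\M$ have the same class, Proposition \ref{chern} gives, for every $\mu\in\Lambda^*$,
\begin{equation}\label{RR}
\chi\big((M_\pi)_\xi,\F_{\pi,\mu}\big)=\sum_{t\in T}I_t,\qquad
I_t=t^{-\mu}\int_{C^t_\xi}e^{[\lambda-\rho]-[\mu]}\,\frac{\Td_t(TB)}{\Td_t(\mathfrak n_c)}.
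\end{equation}
The integrals are taken in the orbifold sense.

For $t=1$ we have $\Td(TB)=e^{[\rho]}\widehat A(TB)$ and $\Td(\mathfrak n_c)=e^{[\rho_c]}\widehat A(\mathfrak n_c)$. Up to trivial bundles, $TB+\Omega=\g_\C$ and $\mathfrak n_c+\mathfrak n_c^*=\kk_\C$. Therefore
$$
\frac{\widehat A(TB)}{\widehat A(\mathfrak n_c)}=\prod_{\alpha\in R_n}\frac{[\alpha]/2}{\sinh([\alpha]/2)}=\widehat A(\p).
$$
Part (ii) now follows from part (i). $\Box$

\section{The moment set and the $K$-types}\label{s.mom}

We prove Theorem \ref{moment}. Replacing $\M$ by $\M_\R$, we assume that $\lambda$ is real; irreducibility will not be used. Put $\Delta=\Phi_\lambda(M_\pi)\cap\tg_+^*$. Both sides of the asserted equality are closed. Since $G$ has no compact factor, $R_n$ spans $\tg^*$ and $Z$ is a neighborhood of $0$.

Suppose that $m_\mu(\pi)\neq0$. Let $\xi$ be rational and interior to both $\tg^*_+$ and $\mu+\rho_c+Z$. By Theorem \ref{main}, $\xi\in\Phi_{\lambda'}(M_\pi)$ for all rational $\lambda'$ near $\lambda$. By properness, $\xi\in\Delta$. Such points are dense in $\tg_+^*\cap(\mu+\rho_c+Z)$, which gives one inclusion. The converse takes three steps.

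\subsection{Choice of a generic point}

Let $m$ be a point of principal orbit type for $K$ in a conormal bundle $T_Q^*B$. Suppose that a non-trivial one-parameter subgroup $\beta$ fixes $m$. It acts trivially on the normal space to $K\cdot m$. So the absolute values of its weights on $T_m(T_Q^*B)$ have sum at most $\tr^+_\beta(\kk)$. But this sum is $\tr^+_\beta(\g)$, which is larger. Hence $\Phi_\lambda$ is a submersion on a dense open subset of $M_\pi$.

Choose a finite set of non-trivial one-parameter subgroups $\beta$ of $T$ with two properties. Each positive-dimensional $T$-stabilizer in $T^*B$ contains one of them, and each hyperplane spanned by elements of $R_n$ is orthogonal to one of them. The walls
$$
\langle\lambda'_x-\xi,\beta\rangle=0,\qquad x\in B^T,
$$
cut the cone of regular dominant pairs $(\lambda',\xi)$ into open convex chambers. Inside a chamber, $\xi$ is a regular value of $\Phi_{\lambda'}$. So there are no strictly semistable points, and $A^{ss}$ is the same for all rational points of the chamber.

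By density, it is enough to treat a rational $\xi\in\Delta$ with the following properties:
\begin{itemize}
\item it is the image of a point where $\Phi_\lambda|_{M_\pi}$ is a submersion;
\item $(\lambda,\xi)$ lies in a chamber $\mathfrak c$;
\item $\xi-\rho_c+\frac12\sum_{R_n}\alpha$ lies on no $\Lambda^*$-translate of a hyperplane spanned by elements of $R_n$.
\end{itemize}
The first property persists for $\lambda'$ near $\lambda$. So the reduced cycle attached to $\mathfrak c$ is non-zero.

\subsection{Difference equations}

For $\nu$ in the root lattice of $\g_\C$ and $\mu\in\Lambda^*$, consider the sheaf $(\F_\pi\otimes\OO(\nu))\boxtimes L_{-\mu}$. Let $\widetilde m(\nu,\mu)$ be its invariant Euler characteristic on $A$. Let $q(\nu,\mu)$ be its invariant Euler characteristic on the set $A^{ss}$ attached to $\mathfrak c$.

By (\ref{RR}), $q$ is a quasi-polynomial. By (\ref{restr}), $q=\widetilde m$ in each of the two cases
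\begin{equation}\label{cases}
(\lambda+\nu,\mu+\rho_c)\in\mathfrak c;\qquad\qquad \nu=0\ \text{ and }\ \mu+\rho_c\in\xi+Z.
\end{equation}
In the second case we use that, by the choice of $\xi$, the point $\mu+\rho_c$ is interior to $\xi+Z$.

Let $\lambda+\nu$ be dominant, and put $\pi_\nu=\Gamma(B,\M\otimes\OO(\nu))$. By Bott's theorem, $\widetilde m(\nu,\cdot)$ is the extension of $\mu\mapsto m_\mu(\pi_\nu)$ which is antisymmetric for the $\rho_c$-shifted action of $W$.

Let $\beta$ be dominant, and let $\mathfrak u$ be the sum of its positive weight spaces in $\g_\C$. Take the Euler characteristic of $H^*(\mathfrak u,\pi_\nu)$ as a module for the centralizer $K_\beta$, and multiply it by the Weyl denominator $\prod(1-e^{-\alpha})$ of $K_\beta$. By the Hochschild--Serre spectral sequence and the Weyl character formula, the result is
\begin{equation}\label{diff}
\prod_{\alpha\text{ weight of }\mathfrak u\cap\p_\C}(1-e^{-\alpha})\ \sum_{\mu\in\Lambda^*}\widetilde m(\nu,\mu)\,e^\mu.
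\end{equation}
The Casselman--Osborne theorem \cite{CO} shows that the weights of $\beta$ on $H^*(\mathfrak u,\pi_\nu)$ are among the numbers $\langle(\lambda+\nu)_x,\beta\rangle-\frac12\tr^+_\beta(\g)$, $x\in B^T$. So (\ref{diff}) is supported at bounded distance from the hyperplanes $\langle(\lambda+\nu)_x-\mu,\beta\rangle=0$, with a bound independent of $\nu$. By antisymmetry, this conclusion holds for non-dominant $\beta$ as well.

Put $\nabla_\alpha F(\mu)=F(\mu)-F(\mu-\alpha)$. We deduce that, for each hyperplane $\mathsf h$ spanned by elements of $R_n$,
\begin{equation}\label{DM}
\Big(\prod_{\alpha\in R_n\setminus\mathsf h}\nabla_\alpha\Big)\,q=0.
\end{equation}
Indeed, by the first case of (\ref{cases}), this holds whenever $(\lambda+\nu,\mu+\rho_c)$ is deep inside the open cone $\mathfrak c$. As $q$ is a quasi-polynomial, it holds everywhere.

\subsection{End of the proof}

We use the interpolation theorem of Dahmen and Micchelli \cite{DM,DPV}: a function on $\Lambda^*$ satisfying the equations (\ref{DM}) is determined by its values on the lattice points of a generic translate of $Z$. The required genericity of $\xi-\rho_c+Z$ is the third property of $\xi$.

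The function $q(0,\cdot)$ is not zero. To see this, put $v(y)=\int_{\CC(\pi)_\xi}e^{[\lambda]-[y]}$. Since $(\lambda,\xi)\in\mathfrak c$, the class $[\lambda]-[\xi]$ is a positive combination of ample classes, so $v(\xi)>0$. The term $I_1$ of (\ref{RR}) is obtained from the polynomial $v$ by the invertible operator $\prod_{R_n}(\partial_\alpha/2)/\sinh(\partial_\alpha/2)$. It is therefore non-zero. It cannot cancel against the other terms, which are polynomials multiplied by non-trivial characters $t^{-\mu}$.

So $q(0,\mu)\neq0$ for some $\mu$ with $b=\mu+\rho_c\in\xi+Z$. By the second case of (\ref{cases}), $b$ is $W$-conjugate to $\mu_1+\rho_c$ for some $K$-type $\mu_1$ of $\pi$.

If $b$ is negative on a simple coroot $\alpha^\vee$, then $\xi-s_\alpha b$ lies on the segment joining $\xi-b$ to $s_\alpha(\xi-b)$. So it lies in $Z$. Repeating this until $b$ is dominant, we get $\xi\in\mu_1+\rho_c+Z$. $\Box$

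\section{Restriction to non-compact subgroups}

Let $H\subset G$ be a closed connected $\theta$-stable subgroup such that $\h_\C$ is the Lie algebra of a connected reductive algebraic subgroup $H_\C\subset\operatorname{Int}(\g_\C)$. Put $L=H\cap K$. Let $\sigma$ be an irreducible $(\h,L)$-module, with contragredient $\sigma^\vee$. Then $\operatorname{Ext}^j_{\h,L}(\pi,\sigma)$ is the dual of
$$
H_j=H_j(\h,L;\pi\otimes\sigma^\vee).
$$
We assume that the intersection of $L$ with the center of $G$ acts trivially on $\pi\otimes\sigma^\vee$, since otherwise all the $H_j$ vanish. We write $L_\C\subset H_\C$ for the complexification of the image of $L$.

Suppose that $\pi$ and $\sigma$ have real infinitesimal characters. Let $X=B\times B_H$ be the product of the flag varieties. Then $\pi\otimes\sigma^\vee=\Gamma(X,\N)$ for a Hodge module $\N$ with real dominant parameter $\chi$, and $\gr\N=\F_\pi\boxtimes\F_{\sigma^\vee}$. Let $\chi'$ be rational regular dominant, with
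\begin{equation}\label{adH}
\langle(\chi-\chi')_x,\beta\rangle\le\tfrac12\tr^+_\beta(\g/\h)
\end{equation}
for all one-parameter subgroups $\beta$ of $H_\C$ and all $x\in X^\beta$. One can take $\chi'=\chi$ if $\chi$ is regular and rational. Any $\chi'$ close to $\chi$ will do if $\h$ contains no non-zero ideal of $\g$.

Let $\Psi:T^*X\to\h_\C^*$ be the complex moment map. Using $\chi'$, form the reduced spaces
$$
\mathcal Y=\Psi^{-1}(0)^{ss}\git H_\C,\qquad
\mathcal R=\big((M_\pi\times M_{\sigma^\vee})\cap\Psi^{-1}(0)\big)^{ss}\git L_\C,
$$
where semistability refers in each case to the group by which one divides.

The module $\N$ induces an $H_\C$-equivariant Hodge module $\widetilde\N$ on $H_\C\times_{L_\C}X\simeq(H_\C/L_\C)\times X$. Let $\mathcal P_j$ be the cohomology in degree $-j$ of its direct image to $X$. This is an $H_\C$-equivariant mixed Hodge $\D_\chi$-module. So $\gr\mathcal P_j$ lives on $\Psi^{-1}(0)$, and induces a coherent sheaf $\mathcal S_j$ on $\mathcal Y$.

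\begin{theo}\label{sub}
(i) For every $j$, the sheaf $\mathcal S_j$ has no higher cohomology, and $H^0(\mathcal Y,\mathcal S_j)\simeq\gr H_j$ for a natural filtration of $H_j$.

(ii) If $\mathcal R$ is compact, all the Ext groups are finite-dimensional, and
$$
\sum_j(-1)^j\dim\operatorname{Ext}^j_{\h,L}(\pi,\sigma)=\chi(\mathcal R,\mathcal K).
$$
Here $\mathcal K$ is induced by the Koszul complex $\wedge^\bullet(\h/\lf)_\C\otimes(\F_\pi\boxtimes\F_{\sigma^\vee})$ of $\Psi$. If $\mathcal R$ is empty, all the Ext groups vanish.
\end{theo}

{\em Proof.} (i) The variety $H_\C/L_\C$ is affine, say of dimension $d$, and $\Gamma(X,-)$ is exact on $\D_\chi$-modules. So $\Gamma(X,\mathcal P_j)$ is the cohomology in degree $d-j$ of the global relative de Rham complex of $\widetilde\N$. The invariant part of this complex is the standard complex $\operatorname{Hom}_L(\wedge^\bullet(\h/\lf),\pi\otimes\sigma^\vee)$. Poincar\'e duality gives $\Gamma(X,\mathcal P_j)^{H_\C}\simeq H_j$. Now apply Proposition \ref{QR} to $\mathcal P_j$, with $S=H_\C$ and $\mathfrak r=\g_\C\oplus\h_\C$. Its hypothesis is exactly (\ref{adH}).

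(ii) Apply Proposition \ref{QR} to $\N$, with $S=L_\C$ and $E=\wedge^j(\h/\lf)_\C$. The weights of $E$ are at most $\tr^+_\beta(\h/\lf)$, so (\ref{ineq}) again follows from (\ref{adH}).

Filter the standard complex $(\wedge^j(\h/\lf)_\C\otimes\Gamma(X,\N))^L$ by $F_{\bullet-j}$. By the proposition, its graded complex computes the invariant hypercohomology of the Koszul complex on the $L_\C$-semistable locus. This is the hypercohomology of $\mathcal K$, whose cohomology sheaves are coherent and supported on $\mathcal R$. It is finite-dimensional if $\mathcal R$ is compact, and zero if $\mathcal R$ is empty. The filtration is exhaustive and bounded below, so its spectral sequence converges to $H_\bullet$. This proves (ii). $\Box$

\end{document}
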